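\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}

\newtheorem*{mainthm}{Main theorem}
\newtheorem*{maincor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{claim}[thm]{Claim}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\rL}{\mathord{\text{\rm L}}}
\newcommand{\rE}{\mathord{\text{\rm E}}}
\newcommand{\ri}{{\rm i}}
\newcommand{\rd}{\,{\rm d}}
\newcommand{\reg}{M_{\rm reg}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
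\newcommand{\dpr}{^{\prime\prime}}

\begin{document}

\title[A common subfactor of the free Araki--Woods factors]{A common subfactor of all \\ type III free Araki--Woods factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the free Araki--Woods factor of the regular representation of $\R$ embeds with expectation into every free Araki--Woods factor of type ${\rm III}$, whatever its modular spectrum. It is the only free Araki--Woods factor with this property.
\end{abstract}

\maketitle

%%%%%%%%%%
\section{Introduction}

To every orthogonal representation $U : \R \curvearrowright H_\R$, Shlyakhtenko \cite{Sh96} attached a von Neumann algebra $\Gamma(H_\R, U)\dpr$ generated by semicircular operators on a full Fock space. It carries a faithful normal state $\varphi_U$, the {\em free quasi-free state}, whose modular group is the second quantization of $U$. Trivial representations of dimension at least two give the free group factors. Nontrivial ones give nonamenable factors of type ${\rm III}$, the {\em free Araki--Woods factors}. We write $\reg$ for the factor of the regular representation $\lambda : \R \curvearrowright \rL^2(\R, \R)$. It is of type ${\rm III_1}$ and its continuous core is $\rL(\F_\infty) \ovt \B(\ell^2)$ \cite{Sh98}.

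Von Neumann's problem for factors asks whether every nonamenable ${\rm II_1}$ factor contains $\rL(\F_2)$. A type ${\rm III}$ factor contains $\B(\ell^2)$, hence every von Neumann algebra with separable predual. In type ${\rm III}$ one therefore has to ask for embeddings {\em with expectation}. The problem then arises already for the free Araki--Woods factors themselves: {\em is there a nonamenable factor that embeds with expectation into all of them?}

The known results on this question are obstructions. By Houdayer, Shlyakhtenko and Vaes \cite[Corollary C]{HSV19}, if $U$ is weakly mixing then every faithful normal state on $\Gamma(H_\R, U)\dpr$ has an amenable centralizer. This rules out $\rL(\F_2)$ and every other nonamenable factor with an almost periodic state. Hayes, Jekel, Kunnawalkam Elayavalli and Nelson \cite[Section 6]{HJKN24} derived further non-embedding results from $1$-bounded entropy. Moreover, let $U_1$ and $U_2$ be such that all their tensor powers are mutually disjoint. Then the two factors have no nontrivial subalgebra in common that is invariant under the modular groups of the free quasi-free states and carries the same state. To our knowledge, it was not known whether two such factors must share any nonamenable subfactor with expectation. We show that the answer to the question above is nevertheless positive.

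\begin{mainthm}
Let $U : \R \curvearrowright H_\R$ be any nontrivial orthogonal representation on a separable real Hilbert space. Then $\Gamma(H_\R, U)\dpr$ contains an irreducible subfactor with expectation that is isomorphic to $\reg$.

Moreover, $\reg$ embeds with expectation into the free product $(B, \varphi_B) \ast (\rL(\F_\infty), \tau)$ for every type ${\rm III_1}$ factor $B$ with separable predual and every faithful normal state $\varphi_B$.
\end{mainthm}

If all convolution powers of the spectral measure of $U$ are singular, no embedding of $\reg$ can preserve the free quasi-free states. We will see that when $U$ is not almost periodic, an arbitrarily small bounded perturbation of $\varphi_U$ removes this obstruction.

Our theorem should be compared with the recent result of Chakraborty \cite[Theorem 1.2]{Ch26}: a free Araki--Woods factor is isomorphic to $\reg$ exactly when $U$ has a nonzero absolutely continuous part and a singular part of dimension at most one. Combining this with the argument of \cite[Section 6]{HJKN24} and the main theorem, we obtain that there is exactly one common subfactor within the class.

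\begin{maincor}
For a free Araki--Woods factor $P$ with separable predual, the following are equivalent.
\begin{enumerate}
\item $P$ embeds with expectation into every type ${\rm III}$ free Araki--Woods factor.
\item $P$ embeds with expectation into $\reg$.
\item $P \cong \reg$.
\end{enumerate}
\end{maincor}

The heart of the proof is Theorem \ref{thm-scalar}. In a free product $B \ast \Gamma(H_\R, U)\dpr$, the modular orbit of an element of the first chaos is a $B$-valued semicircular family, for any state on $B$. It generates a free Araki--Woods algebra as soon as its covariance is {\em scalar}. We solve this equation for the element and the state together, by alternating two moves. The first perturbs the state by an element that almost lies in the centralizer. Such elements can be chosen to have scalar weak limits, and so the perturbation damps the covariance at large times and makes the error integrable. Here we use that sequences which are asymptotically invariant under an ergodic modular group become asymptotically independent of every fixed element; see \cite[Theorem 3.1]{BH16} for a stronger form of this principle in free Araki--Woods factors, and \cite{MV24} for the density of ergodic states. The second move cancels an integrable error by adding new free variables. It rests on the comparison theory of weights of Connes and Takesaki \cite{CT77}, which is used for a related purpose in \cite[Lemma 3.3]{Ch26}. We do not know whether every type ${\rm III}$ free product factor contains $\reg$ with expectation.

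%%%%%%%%%%
\section{Preliminaries}\label{preliminaries}

Apart from ultrapowers, all von Neumann algebras have separable predual. Inner products are linear in the first variable. We refer to \cite{Ta03} for modular theory.

%%%%%
\subsection*{Spectra}

For a bounded continuous function $f$ from $\R$ to a Banach space, $\Sp(f)$ is the support of its Fourier transform, normalized so that $t \mapsto e^{\ri ts}$ has spectrum $\{s\}$. The spectrum of a product of two functions with compact spectra lies in the sum of the spectra. By Bernstein's inequality, $f$ is $R\|f\|_\infty$-Lipschitz whenever $\Sp(f) \subset [-R, R]$. In particular, for a uniformly bounded sequence of such functions, pointwise convergence is locally uniform. If $\alpha$ is a $\sigma$-weakly continuous one-parameter group of isometries, $\Sp_\alpha(x)$ denotes the Arveson spectrum, that is, the spectrum of $t \mapsto \alpha_t(x)$.

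Put $\widehat \kappa(s) = \int \kappa(t) e^{-\ri ts} \rd t$. For every $R \geq 1$, we fix a real even Schwartz function $\kappa_R$ such that $\widehat \kappa_R = 1$ on $[-R - \frac12, R + \frac12]$ and $\widehat \kappa_R = 0$ outside $[-R-1, R+1]$. Then $\kappa_R \ast f = f$ whenever $\Sp(f) \subset [-R, R]$. We also put
$$\chi(t) = \Big(\frac{\sin(t/2)}{t/2}\Big)^2 = \int_{-1}^1 e^{\ri ts} (1 - |s|) \rd s.$$
Thus $\chi$ is even and integrable, $0 \leq \chi \leq 1 = \chi(0)$ and $\Sp(\chi) = [-1, 1]$.

%%%%%
\subsection*{Perturbations of states}

Let $\varphi$ be a faithful normal state on $M$ and let $k \in M$ be self-adjoint. By \cite{Ar73}, there is a unique faithful normal state $\varphi^k$ whose Connes cocycle $[D\varphi^k : D\varphi]_t$ is a scalar multiple of $e^{\ri t(\log \Delta_\varphi + k)} \Delta_\varphi^{-\ri t}$ for every $t$. We write $\alpha^k$ for its modular group, so that $\alpha^0 = \sigma^\varphi$. For self-adjoint $h \in M$ we have $\alpha^{k+h}_t = \Ad(d_t) \circ \alpha^k_t$, where $d_t = 1 + \ri \int_0^t d_r \alpha_r^k(h) \rd r$. It follows that
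\begin{equation}\label{eq-perturb}
\|\alpha_t^{k+h} - \alpha_t^k\| \leq 2 |t| \, \|h\| \quad \text{and} \quad \|d_t - e^{\ri th}\| \leq |t| \sup_{|r| \leq |t|} \|\alpha^k_r(h) - h\|.
\end{equation}
In particular, all the flows $\alpha^k$ have the same elements with norm continuous orbit. If $\rE : M \to B$ is a $\varphi$-preserving conditional expectation and $k \in B$, then $[D\varphi^k : D\varphi]_t \in B$, the state $\varphi^k$ is preserved by $\rE$, and $\alpha^k$ commutes with $\rE$.

The following lemma provides the perturbations that we will use.

\begin{lem}\label{lem-central}
Let $B$ be a type ${\rm III_1}$ factor with a faithful normal state $\psi$. There are self-adjoint contractions $a_n \in B$ such that $\Sp_{\sigma^\psi}(a_n) \subset [-1/n, 1/n]$ and $e^{\ri t a_n} \to \chi(t) 1$ $\sigma$-weakly for every $t \in \R$.
\end{lem}

\begin{proof}
Let $\rho$ be the probability measure $(1 - |s|) \rd s$ on $[-1, 1]$ and let $\omega$ be a nonprincipal ultrafilter on $\N$. We use the Ocneanu ultrapower $B^\omega$ and the following facts from \cite[Section 4]{AH14}, valid for every faithful normal state $\theta$ on $B$. The modular group of $\theta^\omega$ is $(\sigma^\theta)^\omega$. Its centralizer is a ${\rm II_1}$ factor, and it consists of the bounded sequences $(b_n)_n$ with $\lim_\omega \|b_n \theta - \theta b_n\| = 0$.

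Assume first that $B^\theta = \C 1$. Choose a self-adjoint element $b$ with distribution $\rho$ in the centralizer of $\theta^\omega$. The weak limit map $B^\omega \to B$ intertwines the modular groups. So it sends $b^j$ to a scalar, which must be $\int s^j \rd\rho(s)$.

States with trivial centralizer are norm dense among the faithful normal states of $B$ \cite{MV24}. A diagonal argument therefore gives self-adjoint contractions $b_n \in B$ such that $\|b_n \psi - \psi b_n\| \to 0$ and $b_n^j \to \int s^j \rd\rho(s)$ $\sigma$-weakly for all $j$. Then $\sigma_t^\psi(b_n) - b_n \to 0$ strongly for every $t$. Fix $m \geq 1$ and put
$$b_{n,m} = \frac{1}{2\pi m} \int \chi(t/m) \, \sigma_t^\psi(b_n) \rd t.$$
These are self-adjoint contractions with spectrum in $[-1/m, 1/m]$ for $\sigma^\psi$. The sequences $(b_{n,m})_n$ and $(b_n)_n$ define the same element of $B^\omega$, so their powers have the same weak limits along $\omega$. A second diagonal argument gives the sequence $(a_n)_n$.
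\end{proof}

%%%%%
\subsection*{Free Araki--Woods factors}

Let $H$ be the complexification of $H_\R$, let $I$ be its conjugation, and write $U_t = A^{\ri t}$. For $\xi \in \operatorname{dom}(A^{1/2})$, put $\overline \xi = I A^{1/2} \xi$ and $W(\xi) = \ell(\xi) + \ell(\overline \xi)^*$, where $\ell$ denotes left creation on the full Fock space of $H$. Then $W(\xi)^* = W(\overline \xi)$. The algebra $\Gamma(H_\R, U)\dpr$ is generated by these operators and $\varphi_U$ is the vacuum state. With this sign convention,
$$\sigma_t^{\varphi_U}(W(\xi)) = W(U_t \xi), \qquad \varphi_U(W(\eta)^* W(\xi)) = \langle \xi, \eta \rangle.$$
We need three results from \cite{Sh96}.
\begin{itemize}
\item Direct sums of representations give free products with respect to the free quasi-free states.
\item A nonzero representation with nonatomic spectral measure gives a type ${\rm III_1}$ factor.
\item The factor $(T, \varphi_T)$ of a nontrivial rotation of $\R^2$ satisfies $(T, \varphi_T) \cong (T, \varphi_T) \ast (\rL(\F_\infty), \tau)$.
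\end{itemize}

%%%%%
\subsection*{Operator-valued semicircular elements}

Let $B$ be any von Neumann algebra with a faithful normal state $\varphi_B$, put
$$(M, \varphi) = (B, \varphi_B) \ast (\Gamma(H_\R, U)\dpr, \varphi_U),$$
and let $\rE : M \to B$ be the $\varphi$-preserving conditional expectation. The {\em first chaos} $\cS \subset M$ is the $\sigma$-weakly closed $B$-bimodule generated by the operators $W(\xi)$. It is invariant under $\alpha^k$ for every self-adjoint $k \in B$.

By freeness, the $W(\xi)$ form a $B$-valued semicircular family \cite{Sh99, NSS02}, with
\begin{equation}\label{eq-cov}
\rE(W(\xi) b W(\eta)) = \varphi(b) \, \varphi(W(\xi) W(\eta)), \quad b \in B.
\end{equation}
Hence $\rE(\cS) = 0$, and for all $x_1, \dots, x_n \in \cS$ we have the Wick recursion
\begin{equation}\label{eq-wick}
\rE(x_1 \cdots x_n) = \sum_{j = 2}^n \rE\big(x_1 \rE(x_2 \cdots x_{j-1}) x_j\big) \, \rE(x_{j+1} \cdots x_n).
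\end{equation}
Both sides are $\sigma$-weakly continuous in each variable, so it is enough to know \eqref{eq-wick} for elements of the form $a W(\xi) b$. For $x = x^* \in \cS$, the recursion gives $\|\rE(x^{2n})\| \leq 4^n \|\rE(x^2)\|^n$. Since $\varphi$ is faithful, we get
\begin{equation}\label{eq-khintchine}
\|x\| \leq 2 \|\rE(x^2)\|^{1/2} \ \text{ if } x = x^* \in \cS, \qquad \|x\| \leq 3 \|\rE(xx^* + x^*x)\|^{1/2} \ \text{ for all } x \in \cS.
\end{equation}

For self-adjoint elements $k \in B$ and $X \in \cS$, we define the {\em covariance}
$$F_{k, X} : \R \to B, \qquad F_{k, X}(t) = \rE(\alpha_t^k(X) X).$$

\begin{lem}\label{lem-scalar}
Assume that $F_{k, X}(t) = \big(\int e^{-\ri ts} p(s) \rd s \big) 1$ for some integrable function $p \geq 0$. Then $N = \{\alpha_t^k(X) : t \in \R\}\dpr$ is with expectation in $M$. Moreover, $(N, \varphi^k)$ is isomorphic to the free Araki--Woods algebra of the subrepresentation of $\lambda$ with spectral support $\{p > 0\}$, endowed with its free quasi-free state.
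\end{lem}

\begin{proof}
The algebra $N$ is invariant under the modular group of $\varphi^k$, hence is with expectation. Write $X_t = \alpha_t^k(X)$ and $F_{k, X} = g 1$. We have $\rE(X_s X_t) = g(s - t) 1$. By \eqref{eq-wick}, all the elements $\rE(X_{t_1} \cdots X_{t_n})$ are scalars. So $(X_t)_t$ is a centered semicircular family with covariance $g(s - t)$ with respect to $\varphi^k$.

The measure $p(s) \rd s$ is the spectral measure of $X \xi_{\varphi^k}$ for $\log \Delta_{\varphi^k}$. Since $X = X^*$, it follows that $p(-s) = e^s p(s)$ almost everywhere. Realize the complexification of $\lambda$ on $\rL^2(\R)$, with $(A \xi)(s) = e^s \xi(s)$ and $(I\xi)(s) = \overline{\xi(-s)}$. Then $\xi = p^{1/2}$ satisfies $I A^{1/2} \xi = \xi$, and the semicircular family $(W(A^{\ri t} \xi))_t$ has covariance $g(s - t)$. It generates the algebra of the subrepresentation with spectral support $\{p > 0\}$, because $\xi$ is cyclic for this subrepresentation. The two families have the same moments with respect to faithful normal states, which proves the lemma.
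\end{proof}

Finally, we isolate a compactness property. Let $\cL$ be the $\sigma$-weakly closed left $B$-module generated by the operators $W(\xi)$, and put $\|x\|_{\rm r} = \|\rE(xx^*)\|^{1/2}$. We call $x \in \cS$ {\em tight} if it lies in the $\|\cdot\|_{\rm r}$-closure of $\operatorname{span}(\cL B)$. The tight elements form a norm closed $B$-bimodule that is invariant under $\sigma^\varphi$, hence under all $\alpha^k$ with $k \in B$. By \eqref{eq-cov}, we have $\rE(x b y^*) = \varphi(b) \rE(xy^*)$ for $x, y \in \cL$. Also $\|\rE(x b y^*)\| \leq \|x\|_{\rm r} \|b\| \|y\|_{\rm r}$ for all $x, y \in M$. Therefore, if $x$ and $y$ are tight and $(b_n)_n$ is a bounded sequence in $B$, then
\begin{equation}\label{eq-tight}
b_n \to 0 \ \sigma\text{-weakly} \quad \Longrightarrow \quad \|\rE(x b_n y^*)\| \to 0.
\end{equation}

%%%%%%%%%%
\section{Semicircular elements with scalar covariance in free products}

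In this section, $B$ is a type ${\rm III_1}$ factor and $(M, \varphi) = (B, \varphi_B) \ast (\Gamma(H_\R, U)\dpr, \varphi_U)$. We assume that there are a real number $s_0$ and unit vectors $(\xi_i)_{i \in \N}$ in $H$ with the following two properties.
\begin{itemize}
\item[(a)] The spectral support of $\xi_i$ for $\log A$ lies in $[s_0 - \eta_i, s_0 + \eta_i]$, where $\eta_i \to 0$.
\item[(b)] The closed $U$-invariant subspaces generated by the vectors $\xi_i$ and $\overline \xi_i$, $i \in \N$, are pairwise orthogonal.
\end{itemize}

\begin{thm}\label{thm-scalar}
Under these assumptions, for every $\varepsilon > 0$ there are self-adjoint elements $k \in B$ and $X \in \cS$ with $\|k\| \leq \varepsilon$, and an integrable function $p : \R \to (0, \infty]$, such that
$$F_{k, X}(t) = \Big(\int e^{-\ri ts} p(s) \rd s \Big) 1 \quad \text{for all } t \in \R.$$
\end{thm}

\begin{proof}
Write $\sigma = \sigma^\varphi$ and $Y_i = W(\xi_i)$. For $J \subset \N$, consider the $\sigma$-weakly closed $B$-bimodule generated by the $\sigma_t(Y_i)$ and their adjoints, for $i \in J$ and $t \in \R$. Let $\cX_J$ be the set of its self-adjoint tight elements. This is a real Banach space, invariant under every $\alpha^k$. By (b) and \eqref{eq-cov}, if $J$ and $J'$ are disjoint, then
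\begin{equation}\label{eq-add}
F_{k, X + X'} = F_{k, X} + F_{k, X'} \quad \text{for all } X \in \cX_J, \ X' \in \cX_{J'}.
\end{equation}

Let $B_c \subset B$ be the C$^*$-algebra of elements with norm continuous orbit. For self-adjoint $k \in B$, let $\cA_k$ be the Banach $\ast$-algebra $\rL^1(\R, B_c)$ with operations
$$(a \ast b)(t) = \int \alpha^k_r(a(t - r)) \, b(r) \rd r, \qquad a^\sharp(t) = \alpha_t^k(a(-t))^*.$$
When $a$ is scalar, $a \ast b$ is the ordinary convolution. The formula for $\sharp$ makes sense for any function, and every covariance satisfies $F_{k, X}^\sharp = F_{k, X}$.

In the first two claims, $k$ is fixed and we write
$$\psi = \varphi^k, \qquad \alpha = \alpha^k, \qquad u_t = [D\psi : D\varphi]_t, \qquad \beta_t(x) = u_t \sigma_t(x) \quad (x \in B).$$
A {\em row} is a sequence $v = (v_j)_{j \in \N}$ in $B$ with $\|v\|^2 = \|\sum_j v_j v_j^*\| < \infty$. We put $\Phi_v(t) = \sum_j \beta_t(v_j) v_j^*$.

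\begin{claim}\label{claim-rows}
Let $Q \in \cA_k$ be bounded and continuous with $\Sp(Q) \subset [a, b]$, and put $P = Q \ast Q^\sharp$. For every $\eta > 0$, there is a row $v$ such that $\Sp_\beta(v_j) \subset [a - \eta, b + \eta]$ for all $j$ and
$$\|\Phi_v(t) - P(t)\| \leq \eta |t| \, \|P(0)\| \quad \text{for all } t \in \R.$$
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-rows}]
Let $\tau_t = e^{\ri t D_0}$ be translation by $t$ on $\mathcal H = \rL^2(\R) \otimes \ell^2$. We extend $\sigma$ and $\alpha$ to $B \ovt \B(\mathcal H)$ by letting them act on the first tensor factor. The fixed point algebra of $\sigma_t \otimes \Ad(\tau_t)$ is $(B \rtimes_\sigma \R) \ovt \B(\ell^2)$. It is a factor since $B$ is of type ${\rm III_1}$. The projection $e = \mathbf 1_{[-\eta, \eta]}(D_0)$ is infinite in this factor, which therefore contains an element $V_1$ with $V_1 V_1^* = 1$ and $V_1^* V_1 = e$.

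Let $V_0 \in B \ovt \rL^\infty(\R)$ be the unitary $r \mapsto u_r$. The cocycle identity gives $u_t \tau_t \sigma_t(V_0) \tau_{-t} = V_0$. So $V = V_0 V_1$ satisfies
$$V V^* = 1 \quad \text{and} \quad u_t \sigma_t(V) = \tau_{-t} V e^{\ri tD}, \quad \text{where } D = D_0 e, \ \|D\| \leq \eta.$$

For $t \in \R$, define $q_t : \rL^2(B) \otimes \rL^2(\R) \to \rL^2(B)$ by $q_t \zeta = \int \alpha_r(Q(t - r)) \zeta(r) \rd r$. This is bounded because $Q$ is square integrable in norm. Identify $\rL^2(\R)$ with one summand of $\mathcal H$ and extend $q_t$ by zero. A change of variables gives
$$q_t = \alpha_t(q_0) \tau_{-t}, \qquad q_t q_0^* = P(t), \qquad \|q_t\|^2 = \|P(0)\|,$$
and the function $t \mapsto q_t$ has spectrum in $[a, b]$. Using an orthonormal basis of $\mathcal H$, we view $v = q_0 V$ as a row. Then
$$\beta_t(v) = \alpha_t(q_0) \, u_t \sigma_t(V) = q_t V e^{\ri tD}, \qquad \Phi_v(t) = q_t V e^{\ri tD} V^* q_0^*.$$
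Both assertions follow.
\end{proof}

The next claim says that a small integrable error can be cancelled by a small element, at the cost of a scalar term.

\begin{claim}\label{claim-correction}
For every $R \geq 1$ there is a constant $C_R$, independent of $k$, with the following property. Let $J \subset \N$ be infinite and $\delta > 0$. Let $G = G^\sharp \in \cA_k$ be bounded and continuous, with $\Sp(G) \subset [-R, R]$ and $\|G\|_1 \leq \delta$. Then there are a scalar function $\gamma$ and a sequence $X_n \in \cX_J$ such that
\begin{enumerate}
\item $F_{k, X_n} \to \gamma - G$ in norm, locally uniformly on $\R$;
\item $\|X_n\|^2 \leq C_R \delta$ and $\Sp_\alpha(X_n) \subset [-R-2, R+2]$;
\item $\|\gamma\|_1 + \|\gamma\|_\infty \leq C_R \delta$ and $\Sp(\gamma) \subset [-R-2, R+2]$;
\item $\gamma - \delta \, \kappa_R \ast \kappa_R$ is positive definite.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-correction}]
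Put $\kappa = \kappa_R$. We have $\kappa \ast G = G$ and, taking adjoints, $G \ast \kappa = G$. The binomial series defines a self-adjoint square root $S$ of $1 - \delta^{-1} G$ in the unitization of $\cA_k$, with $\|S\| \leq 2$. The function $Q = \delta^{1/2} \kappa \ast S$ is bounded and continuous, it has spectrum in $[-R-1, R+1]$, and
$$P := Q \ast Q^\sharp = \delta \, \kappa \ast \kappa - G.$$
Note that $\|P\|_1 + \|P\|_\infty$ is at most $\delta$ times a constant depending only on $R$.

Fix $0 < \eta \leq 1/4$. Below, $o(1)$ refers to $\eta \to 0$ and is uniform for $t$ in compact sets. Let $v$ be the row given by Claim \ref{claim-rows} for $Q$. Apply the same claim to a scalar Schwartz function of $\rL^2$-norm one with spectrum in $[s_0 - \eta, s_0 + \eta]$. This gives a row $w$ such that
$$\Phi_w(0) = 1, \qquad \Phi_w(t) = e^{\ri ts_0} + o(1), \qquad \Sp_\beta(w_l) \subset [s_0 - 2\eta, s_0 + 2\eta].$$

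Let $\Delta$ be the relative modular operator on $\rL^2(B)$ and let $J_B$ be the modular conjugation. Thus $\Delta^{\ri t} x \xi_\varphi = \beta_t(x) \xi_\varphi$ and $J_B \Delta^{1/2} x \xi_\varphi = x^* \xi_\psi$ for $x \in B$. Let $m_v$ be the sum of the spectral measures of the vectors $v_j \xi_\varphi$ for $\log \Delta$. It is supported in $[-R-2, R+2]$, and
$$\psi(\Phi_v(t)) = \int e^{\ri ts} e^s \rd m_v(s).$$
In particular $m_v$ is finite, with mass bounded independently of $\eta$. So we may put
$$\phi_v(t) = \sum_j \varphi(\beta_t(v_j)^* v_j) = \int e^{-\ri ts} \rd m_v(s).$$
Fix a Schwartz function $\theta$, depending only on $R$, with $\int \theta(r) e^{\ri rs} \rd r = e^{-s}$ for $|s| \leq R + 2$. The last two formulas and Claim \ref{claim-rows} give
\begin{equation}\label{eq-gamma}
\phi_v(t) = \int \theta(r) \, \psi(\Phi_v(r - t)) \rd r = \gamma_0(t) + o(1), \quad \text{where } \gamma_0(t) = \int \theta(r) \, \psi(P(r - t)) \rd r.
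\end{equation}
The function $\gamma_0$ is positive definite, as a limit of positive definite functions. Similarly, the measure $m_w$ is supported in $[s_0 - 2\eta, s_0 + 2\eta]$ and $\int e^s \rd m_w(s) = 1$. Hence
\begin{equation}\label{eq-w}
\sum_l \varphi(\beta_t(w_l)^* w_l) = e^{-s_0} e^{-\ri ts_0} + o(1), \qquad \sum_l |\varphi(\beta_t(w_l)^* w_l)| \leq m_w(\R) \leq e^{1 - s_0}.
\end{equation}

Choose distinct elements $Y_{jl}$, $(j, l) \in \N^2$, among the $Y_i$ with $i \in J$ and $\eta_i \leq \eta$. Uniformly in $j$ and $l$, we have
\begin{equation}\label{eq-Y}
\begin{aligned}
a_{jl}(t) &:= \varphi(\sigma_t(Y_{jl}) Y_{jl}^*) = e^{s_0} e^{\ri ts_0} + o(1), \\
b_{jl}(t) &:= \varphi(\sigma_t(Y_{jl})^* Y_{jl}) = e^{-\ri ts_0} + o(1).
\end{aligned}
\end{equation}
We define
$$Z = \sum_{j, l} v_j Y_{jl} w_l^*.$$
To see that this makes sense, let $Z'$ be any finite partial sum. By (b) and \eqref{eq-cov},
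$$\rE(Z' Z'^*) = \sum a_{jl}(0) \, \varphi(w_l^* w_l) \, v_j v_j^*, \qquad \rE(Z'^* Z') = \sum b_{jl}(0) \, \varphi(v_j^* v_j) \, w_l w_l^*,$$
the sums being over the same set of indices. By \eqref{eq-khintchine}, the partial sums are uniformly bounded. Applying $\varphi$ to the two formulas shows that they converge $\ast$-strongly. In the same way, $\sum_j v_j Y_{jl}$ and $\sum_l w_l Y_{jl}^*$ converge to elements of $\cL$. The part of $Z$ with $l > n$ and the part of $Z^*$ with $j > n$ tend to $0$ in $\|\cdot\|_{\rm r}$ as $n \to \infty$. So $Z$ and $Z^*$ are tight, and $X = Z + Z^*$ belongs to $\cX_J$.

We have $\alpha_t(v_j Y_{jl} w_l^*) = \beta_t(v_j) \sigma_t(Y_{jl}) \beta_t(w_l)^*$. It follows that $\Sp_\alpha(X) \subset [-R-1-4\eta, R+1+4\eta]$. Since $\rE(\alpha_t(Z) Z) = \rE(\alpha_t(Z^*) Z^*) = 0$ by (b), it also follows that
\begin{align*}
F_{k, X}(t) = {} & \sum_j \Big( \sum_l a_{jl}(t) \, \varphi(\beta_t(w_l)^* w_l) \Big) \beta_t(v_j) v_j^* \\
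& + \sum_l \Big( \sum_j b_{jl}(t) \, \varphi(\beta_t(v_j)^* v_j) \Big) \beta_t(w_l) w_l^*.
\end{align*}
By \eqref{eq-w} and \eqref{eq-Y}, the first bracket is $1 + o(1)$, uniformly in $j$. The second is $e^{-\ri ts_0} \phi_v(t) + o(1)$, uniformly in $l$. As $\|\sum_j c_j \beta_t(v_j) v_j^*\| \leq \|v\|^2 \sup_j |c_j|$ for all scalars $c_j$, and likewise for $w$, we obtain in norm
$$F_{k, X}(t) = \Phi_v(t) + \phi_v(t) + o(1) = P(t) + \gamma_0(t) + o(1).$$
Put $\gamma = \delta \, \kappa \ast \kappa + \gamma_0$ and let $\eta$ run through a sequence tending to $0$. This proves (1) and (4). Assertion (3) follows from the definition of $\gamma_0$ in \eqref{eq-gamma}. The norm bound in (2) holds for small $\eta$, because $\|X\|^2 \leq 4 \|F_{k, X}(0)\|$ by \eqref{eq-khintchine}.
\end{proof}

We now show how a perturbation of the state damps the covariance.

\begin{claim}\label{claim-damping}
Let $k \in B$ be self-adjoint, let $X \in \cX_J$ satisfy $\Sp_{\alpha^k}(X) \subset [-R, R]$, and let $0 < \eta \leq 1/2$. There are self-adjoint elements $h_n \in B$ with $\|h_n\| \leq \eta$, and elements $X_n \in \cX_J$ with $\|X_n - X\| \to 0$, such that $\Sp_{\alpha^{k + h_n}}(X_n) \subset [-R-2, R+2]$ and
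$$\big\| F_{k + h_n, X_n}(t) - \chi(\eta t) \, e^{\ri th_n} F_{k, X}(t) \big\| \to 0 \quad \text{for every } t \in \R.$$
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-damping}]
Put $h_n = \eta a_n$, where $(a_n)_n$ is given by Lemma \ref{lem-central} for the state $\varphi^k|_B$. By Bernstein's inequality, $\|\alpha_r^k(h_n) - h_n\| \leq |r|/n$. So \eqref{eq-perturb} gives, for every $t$,
\begin{equation}\label{eq-damp}
\big\| \alpha_t^{k + h_n}(X) - e^{\ri th_n} \alpha_t^k(X) e^{-\ri th_n} \big\| \to 0.
\end{equation}
The function $t \mapsto e^{\ri th_n} \alpha_t^k(X) e^{-\ri th_n}$ has spectrum in $[-R-1, R+1]$. Its integral against $\kappa_{R+1}$ is therefore $X$. Put
$$X_n = \int \kappa_{R+1}(t) \, \alpha_t^{k + h_n}(X) \rd t.$$
This is a Bochner integral in $\cX_J$ and it has the required spectrum. By \eqref{eq-damp} and dominated convergence, $\|X_n - X\| \to 0$. Using \eqref{eq-damp} again, we get
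$$\big\| F_{k + h_n, X_n}(t) - e^{\ri th_n} \, \rE\big(\alpha_t^k(X) \, e^{-\ri th_n} X\big) \big\| \to 0.$$
Since $e^{-\ri th_n} \to \chi(\eta t) 1$ $\sigma$-weakly, the claim follows from \eqref{eq-tight}.
\end{proof}

Let $J \subset \N$ have infinite complement, let $R \geq 1$, and let $g : \R \to \C$ be continuous and integrable. An {\em approximate solution of type} $(J, R, g)$ is a sequence of pairs $(k_n, X_n)$, with $k_n = k_n^* \in B$ and $X_n \in \cX_J$, such that
$$\sup_n \|X_n\| < \infty, \qquad \Sp_{\alpha^{k_n}}(X_n) \subset [-R, R], \qquad F_{k_n, X_n} \to g \ \text{ in norm, locally uniformly.}$$
In this situation, $g$ is bounded, $g^\sharp = g$ and $\Sp(g) \subset [-R, R]$.

\begin{claim}\label{claim-step}
Let $(k_m, X_m)_m$ be an approximate solution of type $(J, R, g)$ and let $\varepsilon > 0$. For every sufficiently large $m$, there is an approximate solution $(k_n', X_n')_n$ of some type $(J', R + 5, g')$ such that
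$$\|k_n' - k_m\| \leq \varepsilon \quad \text{and} \quad \|X_n' - X_m\| \leq \varepsilon \quad \text{for all } n,$$
and such that $g'(t) - g(t) = \int e^{-\ri ts} f(s) \rd s$ for an integrable continuous function $f \geq 0$ that is strictly positive on $[-R, R]$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-step}]
Choose $\delta > 0$ with $C_{R+3} \, \delta \leq \varepsilon^2/4$. Since $g$ is integrable, we can then choose $0 < \eta \leq \min(\varepsilon, 1/2)$ such that
$$\int |g(t)| \big( 1 - \chi(\eta t) + \min(2, \eta |t|) \big) \rd t < \delta/3.$$
Since $\chi$ is integrable, all sufficiently large $m$ satisfy
$$\int \chi(\eta t) \, \|F_{k_m, X_m}(t) - g(t)\| \rd t < \delta/3.$$
Fix such an $m$ and apply Claim \ref{claim-damping} to $(k_m, X_m)$ and $\eta$. Denote the resulting sequences by $h_n$ and $\widetilde X_n$. Put $k_n' = k_m + h_n$ and $F_n = F_{k_n', \widetilde X_n}$. The two inequalities above give
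$$\int \big\| \chi(\eta t) e^{\ri th_n} F_{k_m, X_m}(t) - g(t) \big\| \rd t < 2\delta/3 \quad \text{for all } n.$$
By dominated convergence, $\limsup_n \int \chi(t/T) \|F_n(t) - g(t)\| \rd t \leq 2\delta/3$ for every fixed $T \geq 1$. After discarding finitely many terms, we can thus assume that $\|\widetilde X_n - X_m\| \leq \varepsilon/2$ and find $1 \leq T_n \to \infty$ such that
$$G_n(t) = \chi(t/T_n) \, (F_n(t) - g(t))$$
satisfies $\|G_n\|_1 \leq \delta$. The function $G_n$ is a bounded continuous self-adjoint element of $\cA_{k_n'}$, with spectrum in $[-R-3, R+3]$.

Choose an infinite set $J_1 \subset \N \setminus J$ such that $J' = J \cup J_1$ has infinite complement. Apply Claim \ref{claim-correction} to $k_n'$, $J_1$ and $G_n$, with $R + 3$ in place of $R$. We obtain scalar functions $\gamma_n$ and elements $Z_n \in \cX_{J_1}$ with $\|Z_n\| \leq \varepsilon/2$ and $\Sp_{\alpha^{k_n'}}(Z_n) \subset [-R-5, R+5]$, such that
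$$\|F_{k_n', Z_n}(t) - \gamma_n(t) + G_n(t)\| \leq 1/n \quad \text{for } |t| \leq n.$$
Put $X_n' = \widetilde X_n + Z_n$. Since $F_n - g - G_n = (1 - \chi(\cdot/T_n))(F_n - g)$ tends to $0$ locally uniformly, \eqref{eq-add} shows that
$$F_{k_n', X_n'} - g - \gamma_n \to 0 \quad \text{locally uniformly.}$$

The functions $\gamma_n$ are uniformly bounded and have spectrum in a fixed compact set. So a subsequence converges locally uniformly to a function $\gamma$. By Fatou's lemma, $\gamma$ is integrable. Along this subsequence, $(k_n', X_n')$ is an approximate solution of type $(J', R + 5, g + \gamma)$. Finally, $\gamma - \delta \, \kappa_{R+3} \ast \kappa_{R+3}$ is continuous, integrable and positive definite. Hence $\gamma(t) = \int e^{-\ri ts} f(s) \rd s$ with $f$ continuous, integrable and $f \geq \frac{\delta}{2\pi} \widehat \kappa_{R+3}^{\,2}$.
\end{proof}

We can now finish the proof. The constant sequence $(0, 0)$ is an approximate solution of type $(\emptyset, 1, 0)$. Apply Claim \ref{claim-step} repeatedly, with $2^{-j-1}\varepsilon$ in place of $\varepsilon$ at step $j = 0, 1, \dots$. We obtain approximate solutions of types $(J_j, 1 + 5j, g_j)$. Let $(k^{(j)}, X^{(j)})$ be the term of the $j$-th one to which the claim is applied. Since this term can be taken as far out as we wish, we may assume that
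$$\|F_{k^{(j)}, X^{(j)}}(t) - g_j(t)\| \leq 2^{-j} \quad \text{for } |t| \leq j.$$
By construction, $k^{(j)}$ and $X^{(j)}$ converge in norm to self-adjoint elements $k \in B$ and $X \in \cS$, and $\|k\| \leq \varepsilon$. By \eqref{eq-perturb},
$$F_{k, X}(t) = \lim_j F_{k^{(j)}, X^{(j)}}(t) = \lim_j g_j(t) 1.$$
We have $g_j(t) = \int e^{-\ri ts} p_j(s) \rd s$, where $0 = p_0 \leq p_1 \leq \cdots$ and $p_{j+1} > 0$ on $[-1-5j, 1+5j]$. The integrals $\int p_j = g_j(0)$ converge. So $p = \sup_j p_j$ is integrable and everywhere positive, and $F_{k, X}(t) = (\int e^{-\ri ts} p(s) \rd s) 1$. This finishes the proof of Theorem \ref{thm-scalar}.
\end{proof}

%%%%%%%%%%
\section{Proof of the main theorem}

We first construct the embeddings, without asking for irreducibility.

\begin{thm}\label{thm-embedding}
Let $U : \R \curvearrowright H_\R$ be nontrivial and put $(M, \varphi) = (\Gamma(H_\R, U)\dpr, \varphi_U)$. Then $\reg$ embeds into $M$ with expectation.

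If $U$ is not almost periodic, then for every $\varepsilon > 0$ there are a self-adjoint $k \in M$ with $\|k\| \leq \varepsilon$ and a subalgebra $N \subset M$, globally invariant under the modular group of $\varphi^k$, such that $(N, \varphi^k) \cong (\reg, \varphi_\lambda)$.
\end{thm}

\begin{proof}
{\bf Special case.} Assume that $U$ is not almost periodic. Let $\mu$ be the continuous part of its spectral measure, and pick a point $s_0 > 0$ in the support of $\mu$. Since $\mu$ has no atoms, there are disjoint bounded Borel sets $S_0, S_1, S_2, \ldots \subset (0, \infty)$ of positive $\mu$-measure, containing no eigenvalue of $\log A$, such that $S_i \subset [s_0 - \eta_i, s_0 + \eta_i]$ with $\eta_i \to 0$.

Let $B$ be the free Araki--Woods factor of the spectral subrepresentation for $S_0 \cup -S_0$. It is of type ${\rm III_1}$, and $M$ is the free product of $B$ with the algebra of the complementary subrepresentation. For $i \geq 1$, choose a unit vector $\xi_i$ in the spectral subspace for $S_i$. Then $\overline \xi_i$ lies in the spectral subspace for $-S_i$, so conditions (a) and (b) hold. Theorem \ref{thm-scalar} and Lemma \ref{lem-scalar} give $k$ and $N$.

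{\bf General case.} It remains to treat a nontrivial almost periodic $U$. By the special case, it suffices to find a subalgebra with expectation that is the free Araki--Woods factor of a nonzero subrepresentation of $\lambda$.

The representation $U$ contains a rotation of some frequency $L > 0$. By the free absorption property recalled in Section \ref{preliminaries}, $M$ contains with expectation the free product
$$\big(\rL^\infty([0, L]), \, c e^{-x} \rd x\big) \ast (\Gamma(\R^3, V)\dpr, \varphi_V),$$
where $c$ is a normalizing constant and $V$ is the direct sum of this rotation and the trivial representation on $\R$. We work in this free product, with $B = \rL^\infty([0, L])$. Let $k \in B$ be the function $k(x) = x$. Then $\alpha^k_t = \Ad(e^{\ri tk}) \circ \sigma_t^\varphi$, and this flow fixes $B$ pointwise. Choose $\xi = \overline \xi$ whose spectral measure has mass $e^{-nL/2}$ at $nL$ for $n = -1, 0, 1$, and put $Z = e^{k/4} W(\xi) e^{k/4}$. By \eqref{eq-cov}, for $x \in [0, L]$,
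\begin{align*}
F_{k, Z}(t)(x) &= e^{x/2} e^{\ri tx} \int_0^L e^{-\ri ty} e^{y/2} \, c e^{-y} \rd y \sum_{n = -1}^1 e^{-nL/2} e^{-\ri tnL} \\
&= c \int_{-L-x}^{2L-x} e^{-\ri ts} e^{-s/2} \rd s,
\end{align*}
where we substituted $s = y - x + nL$. The interval of integration always contains $[-L, L]$. Let $\kappa \neq 0$ be a real even Schwartz function such that $\widehat \kappa$ is supported in $[-L, L]$, and put $X = \int \kappa(r) \alpha_r^k(Z) \rd r$. Then
$$F_{k, X}(t) = \iint \kappa(r) \kappa(r') F_{k, Z}(t + r - r') \rd r \rd r' = c \int e^{-\ri ts} \, \widehat \kappa(s)^2 e^{-s/2} \rd s$$
does not depend on $x$. Lemma \ref{lem-scalar} gives the required subalgebra.
\end{proof}

\begin{proof}[Proof of the main theorem]
Put $M = \Gamma(H_\R, U)\dpr$ and let $N \cong \reg$ be the subfactor with expectation given by Theorem \ref{thm-embedding}. The factor $M$ is solid: every diffuse subalgebra with expectation has an amenable relative commutant \cite[Theorem A]{HR15}. The algebra $N' \cap M$ is with expectation and $N$ is nonamenable, so $N' \cap M$ has a minimal projection $e$. Then $Ne \subset eMe$ is an irreducible inclusion with expectation. We have $Ne \cong N$, and $eMe \cong M$ since $M$ is of type ${\rm III}$.

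For the second assertion, write $\rL(\F_\infty) = \Gamma(\ell^2(\N, \R), \id)\dpr$. Conditions (a) and (b) hold with $s_0 = 0$ and $\xi_j = (\delta_{2j} + \ri \delta_{2j+1})/\sqrt 2$. Theorem \ref{thm-scalar} and Lemma \ref{lem-scalar} apply.
\end{proof}

\begin{proof}[Proof of the corollary]
The implication $(3) \Rightarrow (1)$ is the main theorem and $(1) \Rightarrow (2)$ is trivial. The implication $(2) \Rightarrow (3)$ follows from known results; we recall the argument, which is that of \cite[Section 6]{HJKN24}.

Write $P = \Gamma(H_\R, V)\dpr$ and let $P_s \subset P$ be the algebra of the singular part $V_s$ of $V$. By (2), the core $P_s \rtimes \R$ embeds into $\rL(\F_\infty) \ovt \B(\ell^2)$ in a trace preserving way. Let $e \in \rL(\R) \subset P_s \rtimes \R$ be a nonzero projection of finite trace. The corresponding corner of $\rL(\F_\infty) \ovt \B(\ell^2)$ embeds into $\rL(\F_2)$. Let $Q \subset \rL(\F_2)$ be a maximal amenable subalgebra containing the diffuse abelian algebra $\rL(\R)e$. By \cite{HJK23}, the $Q$-bimodule $\rL^2(\rL(\F_2)) \ominus \rL^2(Q)$ is contained in a multiple of the coarse bimodule. For $W(\xi) \in P_s$, the $\rL(\R)e$-bimodule generated by $eW(\xi)e$ is carried by a set $\{(x, y) : x - y \in S\}$ with $S$ Lebesgue negligible. It is therefore disjoint from the coarse bimodule, and $eW(\xi)e \in Q$.

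Thus $\rL(\R)e$ and the elements $eW(\xi)e$ generate an amenable algebra. Letting $e$ increase to $1$, we see that $P_s \rtimes \R$ is amenable, and so is $P_s$. This forces $\dim V_s \leq 1$. Since $P$ is a factor of dimension greater than one, we have $\dim H_\R \geq 2$, so $V$ has a nonzero absolutely continuous part. By \cite[Theorem 1.2]{Ch26}, $P \cong \reg$.
\end{proof}

\end{document}
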